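# An Arakelov inequality with a gap of optimal order for families of curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f:X\to B$ be a semistable family of curves of genus $g\ge2$, smooth over a hyperbolic curve $C\subset B$. We prove that the $m$-th Harder–Narasimhan slope of the Hodge bundle is at most $\bigl(1-\frac{m-1}{30(g-1)}\bigr)\frac{|\chi(C)|}{2}$. The gap has the optimal order for all $m$ and $g$. This extends the inequality in Goujard's criterion for Teichmüller curves to flat subbundles of every signature. It also makes the strict Arakelov inequality of Hu, Lü and Zuo quantitative for Hodge bundles of families of curves.

## 1. Introduction

Let $f:X\to B$ be a semistable family of curves of genus $g\ge 2$, where $X$ is a smooth complex projective surface. Let $S\subset B$ be a finite set containing the critical values. Put $C=B\setminus S$ and assume
$$\ell:=-\chi(C)>0 .$$
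A *flat subbundle* will mean a complex subvariation of Hodge structure $\mathbb L\subset R^1f_*\mathbb C|_C$. We write $\mathbb L^{1,0}\subset f_*\omega_{X/B}$ for the Deligne extension of its $(1,0)$-part. Hyperbolic orbifold curves in $\mathcal M_g$ reduce to this setting by a finite étale cover, which multiplies degrees and $\ell$ by the same number.

Goujard [Go], following Möller [Mö], proved that if $\mathbb L$ has signature $(1,r-1)$, then $\deg\mathbb L^{1,0}\le \ell/2$, and that equality forces $C$ to be a Teichmüller curve.

### Previous results

The classical Arakelov inequality gives $\deg E\le r\ell/2$ for a subsheaf $E\subset f_*\omega_{X/B}$ of rank $r$; see [De, VZ]. The following refinements are known.

* **Strictness.** The inequality is strict for $r=g$ (Tan [Ta], Liu [Liu]), and for subvariations of rank greater than two (Viehweg–Zuo [VZ]). Hu, Lü and Zuo [HLZ] recently proved strictness for every subsheaf of rank $r\ge2$. Their theorem also covers pluricanonical sheaves and higher-dimensional fibres, but gives no uniform gap.
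* **The whole Hodge bundle.** Bieri [Bi] asked whether $2\deg f_*\omega_{X/B}/\ell$ can approach $g$. He excluded this for smooth families, for non-hyperelliptic families, and for bases of small genus. For example, the ratio is less than $g-1$ for non-hyperelliptic families with $g\ge13$. Lin [Lin] recently improved the comparison between the Weil–Petersson and Teichmüller norms by an absolute factor, of size about $1-10^{-12}$. Together with the slope inequality, this gives a factor of similar size when $r=g$.
* **Teichmüller curves.** When $C$ is a Teichmüller curve generated by an Abelian differential, Yu and Zuo [YZ1, YZ2] bounded the individual Harder–Narasimhan slopes. Their proof uses the disjoint sections formed by the zeros of that differential, which a general family does not have.

### New results

Let $t_1\ge\dots\ge t_g$ be the Harder–Narasimhan slopes of $f_*\omega_{X/B}$, repeated with multiplicity.

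**Theorem A.** *For every family as above and $1\le m\le g$,*
$$t_m\le\Bigl(1-\frac{m-1}{30(g-1)}\Bigr)\frac{\ell}{2}.$$
*Consequently every subsheaf $E\subset f_*\omega_{X/B}$ of rank $r$ satisfies*
$$\deg E\le\Bigl(r-\frac{r(r-1)}{60(g-1)}\Bigr)\frac{\ell}{2}.$$
*In particular, $\deg f_*\omega_{X/B}\le\frac{59}{60}\cdot\frac{g\ell}{2}$.*

**Theorem B.** *Let $\mathbb L$ be a flat subbundle of any signature $(r_+,r_-)$, and put $r=\min(r_+,r_-)$. Then*
$$\deg\mathbb L^{1,0}\le\Bigl(r-\frac{r(r-1)}{60(g-1)}\Bigr)\frac{\ell}{2}.$$
*If $\mathbb L$ has signature $(1,1)$ and differs from its complex conjugate $\overline{\mathbb L}$, then*
$$\deg\mathbb L^{1,0}\le\Bigl(1-\frac1{30(g-1)}\Bigr)\frac\ell2 .$$

For $r=1$, the first inequality of Theorem B is Goujard's. To my knowledge, no uniform gap valid for all families was known for subbundles of arbitrary rank, even for rank two in an arbitrary fixed genus. For $r=g$, Bieri's bounds can be numerically stronger on the special classes he treats, while ours needs no hypothesis on the family.

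**Both general bounds have gaps of optimal order.** Teichmüller curves in $\mathcal H^{\rm hyp}(g-1,g-1)$ satisfy
$$t_m=\Bigl(1-\frac{m-1}{g}\Bigr)\frac\ell2$$
for all $m$ [YZ1]. Over Veech's curve of the regular $(2g+1)$-gon, the variation splits into rank two pieces with $\deg\mathbb L_j^{1,0}=\frac{2g+1-2j}{2g-1}\cdot\frac\ell2$ for $1\le j\le g$ [BM]. The sum of the first $r$ pieces has signature $(r,r)$, and its $(1,0)$-part has degree $\bigl(r-\frac{r(r-1)}{2g-1}\bigr)\frac\ell2$. So the gaps can be improved by at most a bounded factor. We do not claim that the constant $30$ is optimal.

### Method

A subbundle $E$ of rank at least two maps $X$ rationally onto a fibred surface $Y$. On each fibre of $Y$ we minimize a Ding-type functional plus a small multiple of the Mabuchi functional. We then bound the Laplacian of the minimum from below, in the spirit of Kiselman's minimum principle. Integration gives an inequality with one error term, which a relative form of Castelnuovo's argument absorbs.

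The variation formulas and the Bochner estimate are of the kind used by Berndtsson [Be] and Schumacher [Sch]. We derive the versions we need. As in [Mö, Go, Lin], the hyperbolic metric of $C$ enters through Royden's theorem. The new ingredients are the choice of functional and the estimate of §5.

## 2. Reduction to an intersection inequality

Let $E\subset f_*\omega_{X/B}$ be a subbundle of rank $m\ge2$, and let $t$ be its smallest Harder–Narasimhan slope. Evaluation defines a rational map from $X$ to the bundle $\mathbb P(E)$ of one-dimensional quotients. Let $h:Y\to B$ be a resolution of the image, with $Y=\mathbb P(E)$ if $m=2$.

Let $L$ be the pullback of $\mathcal O(1)$ to $Y$, and let $F$ be the class of a fibre. Put
$$K=K_{Y/B},\qquad P=L-tF,\qquad \delta=L\cdot F .$$
The class $P$ is nef [Mi], so $P^2\ge0$. The general fibre $Y_b$ is the normalization of an irreducible nondegenerate curve of degree $\delta$ in $\mathbb P^{m-1}$. Let $\gamma$ be its genus.

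Choose a dense Zariski open set $C^\circ\subset C$ over which:

* $h$ is smooth;
* the induced map $\pi:X\dashrightarrow Y$ is a finite morphism, of degree $n$;
* the reduced branch divisor of $\pi$ is étale over the base.

Over $C^\circ$, the map $\pi$ has the local form $(b,z)\mapsto(b,z^j)$. Evaluation factors through a holomorphic section $s$ of $\omega_{X/B}\otimes\pi^*L^{-1}$ that vanishes identically on no fibre. Hence
$$m-1\le\delta,\qquad n\delta\le 2g-2. \tag{1}$$

For a branch point $o\in Y_b$, let $j_o$ be the largest ramification index above $o$. Put
$$N_0=\sum_o\Bigl(1-\frac1{j_o}\Bigr),\qquad N=N_0+\frac14\max(0,\,2\gamma-2+\delta).$$
Since $1-1/j\le (j-1)/2$, Riemann–Hurwitz gives $N_0\le g-1+n(1-\gamma)$. It follows that
$$N\le3(g-1)\quad\text{if } m=2,\qquad N\le 2(g-1)\quad\text{if } m\ge3. \tag{2}$$
Indeed, if $m=2$, then $\gamma=0$, $\delta=1$ and $n\le2g-2$. If $m\ge3$, then $\delta\ge2$, and
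$$N\le g-1+(1-\gamma)(n-\tfrac12)+\tfrac\delta4\le g-1+n-\tfrac12+\tfrac\delta4\le g-1+\tfrac{n\delta}2 .$$
The last step is $(\delta-2)(2n-1)\ge0$.

**Lemma 1.** *Put $k=0$ if $m=2$, and $k=\lceil(\delta-1)/(m-2)\rceil$ if $m\ge3$. Then*
$$K\cdot P\le(2k-1)P^2 .$$

*Proof.* If $m=2$, then $K\equiv-2L+(\deg E)F$ and $L^2=\deg E$. Thus $K\cdot P=-P^2$.

Let $m\ge3$. Let $\varpi:Z\to B$ be the bundle of lines in $E$, and let $I\subset Y\times_BZ$ be the zero divisor of $\mathcal O_Z(-1)\to L$. It is a $\mathbb P^{m-2}$-bundle over $Y$, so it is smooth and irreducible. The map $I\to Z$ is generically finite of degree $\delta$. Hence it is finite and flat outside a subset of $Z$ of codimension at least two. There, the direct image $\mathcal G$ of $L^k|_I$ is locally free of rank $\delta$.

Take determinants of cohomology over $Z$ in
$$0\to L^{k-1}\otimes\mathcal O_Z(-1)\to L^k\to L^k|_I\to0 .$$
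By Riemann–Roch, $\det\mathcal G=\varpi^*\mathcal M\otimes\mathcal O_Z(a)$ for a line bundle $\mathcal M$ on $B$, where
$$a=(k-1)\delta+1-\gamma,\qquad 2\deg\mathcal M=(2k-1)L^2-K\cdot L .$$

A general hyperplane section of the image of $Y_b$ consists of $\delta$ points in linearly general position in $\mathbb P^{m-2}$. Since $\delta\le k(m-2)+1$, they impose independent conditions on forms of degree $k$ [ACGH, III.1–2]. So $\varpi^*\mathrm{Sym}^kE\to\mathcal G$ is generically surjective. Take its $\delta$-th exterior power, extend across codimension two, and push forward to $B$. This shows that $a\ge0$ and gives a nonzero map
$$\textstyle\bigwedge^\delta\mathrm{Sym}^kE\longrightarrow\mathcal M\otimes\mathrm{Sym}^aE^\vee .$$
Tensor products of semistable bundles are semistable in characteristic zero. Thus all slopes of the source are at least $\delta kt$, and all slopes of the target are at most $\deg\mathcal M-at$. Therefore
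$$0\le2\bigl(\deg\mathcal M-(a+\delta k)t\bigr)=(2k-1)P^2-K\cdot P.\qquad\square$$

Sections 3–6 prove the following statement.

**Proposition 2.** *Let $\theta>0$ satisfy $\kappa:=1+\theta(2\gamma-2)>0$. Then*
$$t+\frac{\kappa}{2\delta}P^2-\theta\,K\cdot P\le(1-\Gamma)\frac\ell2,\qquad\text{where}\quad\Gamma=\frac{\theta\delta\,(3-4\theta N)}{4+11\,\theta\delta}.$$

*Proof of Theorem A.* Write $G=g-1$. We claim that, for $E$ as above,
$$t\le\Bigl(1-\frac{m-1}{30G}\Bigr)\frac\ell2. \tag{3}$$
By Lemma 1 and Proposition 2, it suffices to choose $\theta$ so that $\kappa>0$, $2\theta\delta(2k-1)\le\kappa$, and $\Gamma\ge(m-1)/(30G)$.

If $m=2$, take $\theta=1/(8G)$. Then $\kappa>0$ and $k=0$. By (2),
$$\Gamma\ge\frac1{8G}\cdot\frac{3/2}{4+11/8}=\frac3{86G}>\frac1{30G}.$$

If $m\ge3$, define $\theta$ by $\theta\delta=(m-1)/(16G)$. Then $\theta\delta\le1/16$. By (1), $\theta\le1/(16G)$, so $\kappa\ge1-1/(8G)$. By (2), $\theta N\le1/8$. Hence
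$$\Gamma\ge\frac{m-1}{16G}\cdot\frac{5/2}{4+11/16}=\frac{m-1}{30G}.$$
Also $2k-1\le(2\delta+m-6)/(m-2)$ and $\delta\le 2G$, so
$$2\theta\delta(2k-1)\le\frac{(m-1)(4G+m-6)}{8G(m-2)}.$$
For $m=3$, the right side is $1-3/(4G)$. For $4\le m\le G+1$, it is at most $\frac{15}{16}(1-1/G)$. Both are at most $\kappa$. This proves (3).

For $m\ge2$, apply (3) to the step of the Harder–Narasimhan filtration whose smallest slope is $t_m$. Its rank is at least $m$, so the stated bound follows. The case $m=1$ is the classical inequality. Finally, a subsheaf of rank $r$ has degree at most $t_1+\dots+t_r$. $\square$

*Proof of Theorem B.* The local monodromies are unipotent, so the Deligne extension of $\mathbb L$ has degree zero. Its quotient by $\mathbb L^{1,0}$ is dual to $(\overline{\mathbb L})^{1,0}$. Thus $\mathbb L^{1,0}$ and $(\overline{\mathbb L})^{1,0}$ have the same degree. They are subbundles of $f_*\omega_{X/B}$ of ranks $r_+$ and $r_-$. Apply Theorem A to the one of smaller rank.

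For the second assertion, we may assume that the common degree is positive. Then neither line bundle is preserved by the Gauss–Manin connection, so they generate $\mathbb L$ and $\overline{\mathbb L}$ respectively. They are therefore distinct. Their direct sum is a semistable subsheaf of rank two, and so its slope is at most $t_2$. $\square$

## 3. A functional on the fibres

We use $dd^c=\frac i{2\pi}\partial\bar\partial$. On a curve with coordinate $z$, we identify a $(1,1)$-form with its coefficient relative to $\frac i{2\pi}dz\wedge d\bar z$. The letters $b,z,y$ denote coordinates on the base, on the fibres of $X$, and on the fibres of $Y$. A Hermitian metric on a line bundle is written $e^{-\psi}$, and its curvature form is $dd^c\psi$. We often omit $\pi^*$.

Fix a smooth Hermitian metric on $E$ over all of $B$. It induces a weight $\psi_0$ on $L$ whose curvature is semipositive on fibres. If $(\omega_i)$ is an orthonormal basis of $E_b$, then
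$$|s|^2e^{\psi_0}=\sum_i|\omega_i|^2$$
is a measure on $X_b$. Let $\sigma_0$ be its pushforward to $Y_b$. Fix also a smooth weight $\varphi_0$ on $K$ over all of $Y$.

For $b\in C^\circ$ and a real $C^2$ function $u$ on $Y_b$, put
$$\psi=\psi_0+u,\qquad \nu=\nu_u=\frac{dd^c\psi}{\delta},\qquad \sigma=\frac{e^u\sigma_0}{\int e^u\sigma_0}.$$
Both $\nu$ and $\sigma$ have mass one. When $\nu\ge0$, define
$$\mathcal F_b(u)=\log\int e^u\sigma_0-\frac\kappa2\int u\,(\nu_0+\nu)+\theta\delta\int(\log\nu-\varphi_0)\,\nu+\theta\int u\,dd^c\varphi_0 .$$
By the definition of $\kappa$, adding a constant to $u$ does not change $\mathcal F_b(u)$.

Where $\nu>0$, the first variation in a direction $\dot u$ is $\int\dot u\,R$, with
$$R=\sigma-\kappa\nu+\theta\,dd^c\log\nu . \tag{4}$$
The second variation is
$$\int\dot u^2\sigma-\Bigl(\int\dot u\,\sigma\Bigr)^2+\frac\kappa\delta\int|\dot u_y|^2+\frac\theta\delta\int\frac{(dd^c\dot u)^2}{\nu}. \tag{5}$$
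It is positive unless $\dot u$ is constant.

Over a small disc $\Delta\subset C^\circ$, choose a smooth trivialization $Y|_\Delta\simeq\Delta\times Y_0$ that is given, near the branch divisor, by holomorphic coordinates $(b,y)$ in which this divisor is $y=0$. The local form of $\pi$ shows that $\sigma_0$ and all its derivatives in $b,\bar b$ are $O(|y|^{-2+2/n})$ there. Elsewhere $\sigma_0$ is smooth. Hence $b\mapsto\sigma_0$ is a smooth map into $L^p(Y_0)$ for some fixed $p>1$. Recall that $W^{2,p}(Y_0)$ is a Banach algebra contained in $C^0$, and that $W^{4,p}\subset C^2$.

**Lemma 3.** *For each $b\in C^\circ$, the equation $R=0$ has a solution $u_b\in W^{4,p}$ with $\nu>0$, unique up to a constant. Locally, $u_b$ can be chosen to depend smoothly on $b$ in $W^{4,p}$. The function $U(b)=\mathcal F_b(u_b)$ is smooth on $C^\circ$. In a coordinate centred at any point of $B\setminus C^\circ$,*
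$$U(b)\le\log\log(1/|b|)+O(1). \tag{6}$$

*Proof.* **Uniqueness and smooth dependence.** Uniqueness follows from (5). The map $(b,u)\mapsto R$ is smooth, with values in the space $L^p_0$ of $L^p$ forms of integral zero. Its linearization in $u$ is a compact perturbation of the isomorphism
$$W^{4,p}/\mathbb R\to L^p_0,\qquad\dot u\mapsto\frac\theta\delta\,dd^c\Bigl(\frac{dd^c\dot u}\nu\Bigr).$$
The linearization is injective by (5), and hence invertible. So the implicit function theorem applies at every solution.

**Existence.** Let $\nu^*$ be the area form of mass one of a constant curvature metric, so that $dd^c\log\nu^*=(2\gamma-2)\nu^*$. Choose $u^*$ with $\nu_{u^*}=\nu^*$. Replace $\sigma_0$ by
$$\sigma_0^\tau=(1-\tau)e^{-u^*}\nu^*+\tau\sigma_0,\qquad 0\le\tau\le1 .$$
For $\tau=0$, the function $u^*$ is a solution. The set of $\tau$ admitting a solution is open, by the preceding argument.

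To prove that it is closed, normalize solutions by $\max u=0$. Since $dd^cu\ge-\delta\nu_0$, Green's formula bounds $u$ in $L^{p/(p-1)}$. Jensen's inequality then bounds $\int e^u\sigma_0^\tau$ away from zero. So $\sigma$ is bounded in $L^p$.

Write $\nu=e^w\nu^*$. Let $w_0$ be the solution of $\theta\,dd^cw_0=\nu^*-\sigma$ with mean zero. It is bounded in $W^{2,p}$, and the equation $R=0$ becomes
$$\theta\,dd^c(w-w_0)=\kappa(e^w-1)\nu^* .$$
The right side is Hölder continuous, so $w-w_0$ is $C^2$. At its maximum we have $w\le0$, and at its minimum $w\ge0$. Hence $|w|\le\max w_0-\min w_0$. Elliptic estimates now bound $w$ in $W^{2,p}$ and $u$ in $W^{4,p}$. Weak compactness gives closedness.

**Growth.** The function $\tau\mapsto\mathcal F_b(\tau u_b)$ is convex and continuous on $[0,1]$, with derivative zero at $1$. Therefore
$$U(b)\le\mathcal F_b(0)=\log\sum_i\int_{X_b}|\omega_i|^2+\theta\delta\int_{Y_b}\log(\nu_0e^{-\varphi_0})\,\nu_0 .$$
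By semistability, $\int_{X_b}|\omega_i|^2=O(\log(1/|b|))$.

The last term is bounded above, because $\nu_0e^{-\varphi_0}$ is uniformly bounded. To see this, take coordinates $(y_1,y_2)$ near any point of $Y$. On a smooth fibre, $dy_1$ and $dy_2$ are, up to sign, $h_{y_2}$ and $h_{y_1}$ times the local generator $(dy_1\wedge dy_2)/db$ of $K$. So the restriction of a smooth $(1,1)$-form on $Y$ is bounded by a constant times $e^{\varphi_0}$. This proves (6). $\square$

## 4. Variation in the base

In §§4–5, let $u$ be any **smooth** real function on $Y|_\Delta$ with $\nu>0$ on the fibres. We do not assume $R=0$. We compute at the centre $b=0$.

Let $V=\partial_b+v\,\partial_z$ be a smooth lift of $\partial_b$ to $X$. The Beltrami differential $\mu=v_{\bar z}$ represents the Kodaira–Spencer class. Put $\rho=|s|^2e^\psi$. Multiplying $s$ by a constant changes $\mathcal F$ only by a constant, so we may assume $\int_{X_0}\rho=1$. Then $\pi_*\rho=\sigma$ on $Y_0$.

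For one-forms on $X_0$ with values in $\pi^*L^{-1}$, use the norm $\|\cdot\|^2=\int|\cdot|^2e^\psi$. Put $D=e^{-\psi}\partial_ze^{\psi}$. We write $\psi(V,\bar V)$ for the complex Hessian of $\psi$ evaluated on $V$. Define
$$s_1=s_b+(vs)_z+(V\psi)s,\qquad s_2=s_1-\langle s_1,s\rangle s .$$

The Lie derivative of the fibre measure $\rho$ along $V$ is $\rho_b+(v\rho)_z=s_1\bar se^\psi$. In particular, $s_1$ is globally defined. We have $(\bar Vv)_z=\bar V(v_z)+|\mu|^2$, so a further Lie derivative along $\bar V$ gives
$$|s_1|^2e^\psi+\bigl(\psi(V,\bar V)-|\mu|^2\bigr)\rho+\bigl((\bar Vv)\rho\bigr)_z .$$
The last term integrates to zero, since $(\bar Vv)\partial_z$ is a global vertical vector field. Thus
$$\partial_b\partial_{\bar b}\log\int_{X_b}\rho=\int_{X_0}\psi(V,\bar V)\rho+\|s_2\|^2-\|\mu s\|^2 . \tag{7}$$

On $Y$, consider the horizontal lift
$$H=\partial_b+v_H\partial_y,\qquad v_H=-\psi_{b\bar y}/\psi_{y\bar y}.$$
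It is orthogonal to the fibres with respect to $dd^c\psi$. Put $\mu_H=(v_H)_{\bar y}$ and $c=\psi(H,\bar H)$. Define $\xi$ by $d\pi(V)=H+\xi\,\partial_y$. Then
$$\psi(V,\bar V)=c+\delta\,\nu|\xi|^2,\qquad \xi_{\bar z}=\mu\,\pi_z-\mu_H\,\overline{\pi_z}. \tag{8}$$
Here $\nu|\xi|^2$ is the squared length of $\xi$ in the metric $\nu$, a function on $X_0$. Set
$$J=\int_{X_0}\nu|\xi|^2\rho,\qquad M=\int_{Y_0}|\mu_H|^2\nu,\qquad \varepsilon=1-\|\mu s\|^2+\|s_2\|^2+\delta J .$$
Finally, define a form on $C^\circ$ by
$$\Theta=h_*\Bigl(\frac\kappa{2\delta}(dd^c\psi_0)^2-\theta\,dd^c\varphi_0\wedge dd^c\psi_0\Bigr).$$

**Lemma 4.** *At $b=0$,*
$$dd^c\bigl[\mathcal F_b(u)\bigr]-\Theta=-1+\varepsilon+\theta\delta M+\int_{Y_0}c\,R .$$

*Proof.* Put $\varphi=\log\nu$, a weight on $K$. Since $dd^c$ commutes with integration along fibres, the left side equals
$$dd^c\log\int_{X_b}\rho-\frac\kappa{2\delta}h_*(dd^c\psi)^2+\theta\,h_*(dd^c\varphi\wedge dd^c\psi).$$
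By (7) and (8), the first term is $\int c\,\sigma+\varepsilon-1$. Computing in the frame $(H,\partial_y)$ gives
$$h_*(dd^c\psi)^2=2\delta\int c\,\nu,\qquad h_*(dd^c\varphi\wedge dd^c\psi)=\int c\,\varphi_{y\bar y}+\delta\int\varphi(H,\bar H)\,\nu .$$
Now apply (7) to the family $Y$, with $s=1$, weight $\varphi$ and lift $H$. The mass of $\nu$ is constant, and $\nu_b+(v_H\nu)_y=0$. So the left side of (7) and $s_1$ both vanish, and $\int\varphi(H,\bar H)\nu=M$. The terms containing $c$ add up to $\int cR$ by (4). $\square$

## 5. The estimate on one fibre

**Lemma 5.** *If $|\mu|\le1$ on $X_0$, then*
$$\varepsilon+\theta\delta M\ge\Gamma-\theta\delta\,\|R\|_{L^1}.$$

*Proof.* **Step 1: a holomorphic quadratic differential.** The Hodge decomposition of the $\pi^*L^{-1}$-valued $(0,1)$-form $\mu s$ is an orthogonal sum
$$\mu s=\bar\alpha e^{-\psi}+\zeta_{\bar z}.$$
Here $\alpha\in H^0(X_0,K_{X_0}\otimes\pi^*L)$, and $\zeta$ is a smooth section of $\pi^*L^{-1}$. Differentiating the definition of $s_2$ gives
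$$(s_2)_{\bar z}=D(\mu s)+\delta\nu\,\xi\,\overline{\pi_z}\,s .$$
Integration by parts now gives the two identities
$$\|\zeta_{\bar z}\|^2=\langle\mu s,\zeta_{\bar z}\rangle=\langle s_2,D\zeta\rangle+\int\delta\nu\,\xi\,\overline{\pi_z}\,s\bar\zeta e^\psi,$$
$$\|\zeta_{\bar z}\|^2=\|D\zeta\|^2+\int\delta\nu|\pi_z|^2|\zeta|^2e^\psi .$$
By Cauchy–Schwarz, they imply $\|\zeta_{\bar z}\|^2\le\|s_2\|^2+\delta J$.

Put
$$\rho'=|\alpha|^2e^{-\psi},\qquad \varepsilon_0=1-\int\rho'=1-\|\mu s\|^2+\|\zeta_{\bar z}\|^2 .$$
Since $\|\mu s\|\le1$, we obtain
$$0\le\varepsilon_0\le\varepsilon,\qquad \delta J\le\varepsilon. \tag{9}$$
The holomorphic quadratic differential $q=s\alpha$ satisfies $|q|=\sqrt{\rho\rho'}$ and $\int\mu q=1-\varepsilon_0$.

Away from the branch points, define functions on $Y_0$ by
$$x=\frac{\sigma}{\nu},\qquad x'=\frac{\pi_*\rho'}{\nu},\qquad \eta=\min(1,1/x').$$
Cauchy–Schwarz over the sheets gives $\pi_*|q|\le\sqrt{xx'}\,\nu$. Hence
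$$\int x\,\nu=1,\qquad\int x'\nu=1-\varepsilon_0,\qquad\int\sqrt{xx'}\,\nu\ge1-\varepsilon_0. \tag{10}$$
The measure $\rho+\rho'-2\operatorname{Re}(\mu q)$ is nonnegative and has mass $\varepsilon_0$. Since $0\le\eta\le1$,
$$2\operatorname{Re}\int_{X_0}\eta\,\mu q\ge\int_{Y_0}\eta(x+x')\nu-\varepsilon_0. \tag{11}$$

**Step 2: the energy of the cutoff.** We claim that
$$\theta\int_{Y_0} x'|\eta_{\bar y}|^2\le\theta N+\int_{Y_0}(1-\eta)(1-x)\nu+\|R\|_{L^1}. \tag{12}$$
This is clear if $\alpha=0$, so assume $\alpha\ne0$ and put $\Lambda=\log x'$.

If $z_1(y),\dots,z_n(y)$ are the local inverses of $\pi$, then
$$x'\nu e^\psi=\sum_i\bigl|\alpha(z_i(y))\,z_i'(y)\bigr|^2. \tag{13}$$
The logarithm of the right side is subharmonic. So, away from the branch points, (4) gives
$$\theta\,dd^c\Lambda\ge-\theta\delta\nu-\theta\,dd^c\log\nu=-(\kappa+\theta\delta-x)\nu-R. \tag{14}$$
Near a branch point $o$, the functions inside the absolute values in (13) are meromorphic in a root of $y$, and are $O(|y|^{-1+1/j_o})$. Thus $\Lambda$ equals $-\lambda_o\log|y|^2$ plus a smooth function of that root, for some $\lambda_o\le1-1/j_o$.

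Let $\Phi(\Lambda)=\Lambda-1+e^{-\Lambda}$ for $\Lambda\ge0$, and $\Phi(\Lambda)=0$ otherwise. Away from the branch points, $\Phi(\Lambda)$ is locally $C^{1,1}$, and almost everywhere
$$dd^c\Phi(\Lambda)=(1-\eta)\,dd^c\Lambda+x'|\eta_{\bar y}|^2 .$$
Integrate over the complement of small discs around the branch points. By Stokes' theorem, the left side tends to $\sum_o\max(\lambda_o,0)\le N_0$ as the discs shrink. With (14), this gives
$$\theta\int x'|\eta_{\bar y}|^2\le\theta N_0+\int(1-\eta)(\kappa+\theta\delta-x)\nu+\|R\|_{L^1}.$$
Now $\kappa+\theta\delta=1+\theta(2\gamma-2+\delta)$. Also $1-\eta\le x'/4$, so $\int(1-\eta)\nu\le1/4$. This proves (12).

**Step 3: integration by parts.** The $(1,0)$-form $\eta\,q\,\xi/\pi_z$ is locally Lipschitz outside finitely many points of $X_0$. It is bounded, because (13) gives
$$\eta^2|\alpha/\pi_z|^2\le\eta^2x'\nu e^\psi\le\nu e^\psi .$$
So Stokes' theorem produces no boundary terms at those points. Using (8), we obtain
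$$\Bigl|\int_{X_0}\eta\,\mu q\Bigr|\le\int_{X_0}\eta\,|\mu_H|\,|q|+\int_{X_0}|\eta_{\bar y}|\,|\xi|\,|q| .$$
Use $\pi_*|q|\le\sqrt{xx'}\,\nu$ in the first term and $|q|=\sqrt{\rho\rho'}$ in the second. The arithmetic–geometric mean inequality gives
$$2\Bigl|\int_{X_0}\eta\,\mu q\Bigr|\le M+\int_{Y_0}\eta^2xx'\nu+\frac J\theta+\theta\int_{Y_0} x'|\eta_{\bar y}|^2 .$$
Combining this with (11) and (12) yields
$$M+\frac J\theta\ge\int_{Y_0} T\nu-\varepsilon_0-\theta N-\|R\|_{L^1}, \tag{15}$$
where
$$T=\eta(x+x')-\eta^2xx'+(1-\eta)(x-1).$$

**Step 4: an elementary inequality.** We have
$$T+x+\tfrac54x'\ge3\sqrt{xx'}. \tag{16}$$
If $x'\le1$, the left side is $(2-x')x+\frac94x'\ge x+\frac94x'\ge3\sqrt{xx'}$. If $x'\ge1$, the left side is $(2-\eta)x+(\frac54+\eta^2)x'$. In that case (16) follows from the arithmetic–geometric mean inequality and
$$(2-\eta)(\tfrac54+\eta^2)-\tfrac94=(1-\eta)(\eta-\tfrac12)^2\ge0 .$$

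By (10) and (16), $\int T\nu\ge\frac34-\frac74\varepsilon_0$. Multiply (15) by $\theta\delta$ and use (9):
$$\Bigl(1+\frac{11}4\theta\delta\Bigr)\varepsilon+\theta\delta M\ge\theta\delta\Bigl(\frac34-\theta N-\|R\|_{L^1}\Bigr).$$
Since $M\ge0$, division by $1+\frac{11}4\theta\delta$ proves the lemma. $\square$

## 6. Proof of Proposition 2

Let $\beta$ be the form on $C$ whose pullback to the universal covering disc is
$$\frac i{2\pi}\frac{db\wedge d\bar b}{(1-|b|^2)^2}.$$
By Gauss–Bonnet, $\int_C\beta=\ell/2$. We first prove
$$dd^cU\ge\Theta-(1-\Gamma)\beta\qquad\text{on } C^\circ. \tag{17}$$

Royden's theorem [Ro] says that a holomorphic map from the disc, with metric $|db|/(1-|b|^2)$, to Teichmüller space does not increase infinitesimal lengths. The Teichmüller norm of a tangent vector is the infimum of $\|\mu\|_\infty$ over the Beltrami differentials representing it.

Fix a point of $C^\circ$. Choose a coordinate $b$ centred there, scaled so that the coefficient of $\beta$ at $0$ is less than $1$. The Kodaira–Spencer class of $\partial_b$ then has a representative of supremum norm less than $1$.

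This representative can be taken smooth. Indeed, approximate it in $L^1$ by smooth Beltrami differentials of no larger supremum norm, and correct the small error in the class within a fixed finite-dimensional space of smooth representatives. Every smooth representative has the form $v_{\bar z}$ for a smooth lift $V$, since a lift can be changed by any vertical field. So we may choose $V$ with $|\mu|\le1$ on $X_0$.

After shrinking $\Delta$, fibrewise mollification gives smooth functions $u^{(j)}$ converging to the family $(u_b)$ of Lemma 3 in $C^2(\Delta,W^{4,p}(Y_0))$. Then:

* $\nu^{(j)}>0$ for large $j$;
* $\mathcal F_b(u^{(j)})\to U(b)$ in $C^2(\Delta)$;
* $R^{(j)}\to0$ in $L^p(Y_0)$;
* the functions $c^{(j)}$ are uniformly bounded on $Y_0$, because $W^{4,p}\subset C^2$.

Apply Lemmas 4 and 5 to $u^{(j)}$ and pass to the limit. The coefficient of $dd^cU-\Theta$ at $0$ is at least $-(1-\Gamma)$. Now rescale $b$ so that the coefficient of $\beta$ tends to $1$. This proves (17).

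It remains to integrate. Near a point of $B\setminus C^\circ$, let $\overline U(r)$ be the mean of $U$ on the circle $|b|=r$. Then
$$\limsup_{r\to0}\,r\,\overline U{}'(r)\ge0 .$$
Otherwise $\overline U(r)$ would grow at least like a positive multiple of $\log(1/r)$, contradicting (6).

Remove a small disc around each point of $B\setminus C^\circ$. By Stokes' theorem, the integral of $dd^cU$ over the complement is $-\frac12\sum r\,\overline U{}'(r)$. For suitable radii tending to zero, this is at most $o(1)$. Hence (17) gives
$$\frac{\kappa}{2\delta}L^2-\theta\,K\cdot L=\int_{C^\circ}\Theta\le(1-\Gamma)\frac\ell2 .$$
The equality holds because $\psi_0$ and $\varphi_0$ are smooth on the compact surface $Y$.

Finally, substitute $L=P+tF$. Since $K\cdot F=2\gamma-2$ and $\kappa-\theta(2\gamma-2)=1$, the left side becomes
$$t+\frac\kappa{2\delta}P^2-\theta\,K\cdot P .$$
This proves Proposition 2 and completes the proofs of Theorems A and B. $\square$
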